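\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbI}{\mathbb{I}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\rZ}{\mathrm{Z}}
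\newcommand{\sh}{\mathbin{\sqcup\mkern-3mu\sqcup}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\rank}{rank}
\begin{document}
\title{On the linear independence of Zhao's finite multiple zeta values of fixed weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Zhao conjectured that the values $\zeta_{\calA}(k_1,\dots,k_r,2,1)$ of weight $k$ with $k_i\in\{2,3\}$ form a basis of the space of finite multiple zeta values of weight $k$, and Seki recently showed that they span it.
We prove that, for every sufficiently large $k$, at least $2^{k/3}/k^2$ of them are linearly independent over $\bbQ$.
This exceeds their total number raised to the power $0.82$.
The bound remains true after restriction to any set of primes of positive upper density.
The proof uses two families of Hankel determinants.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
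By an \emph{index} we mean a tuple $\bk=(k_1,\dots,k_r)$ of positive integers with $r\geq0$.
Its \emph{weight} is $k_1+\cdots+k_r$, and $\bbI_k$ denotes the set of indices of weight $k$.
For a prime $p$, put
\[
\zeta_{<p}(\bk)\coloneqq\sum_{0<n_1<\cdots<n_r<p}\frac{1}{n_1^{k_1}\cdots n_r^{k_r}},
\]
with the value $1$ when $r=0$.
The reductions of these sums define the \emph{finite multiple zeta value}
\[
\zeta_{\calA}(\bk)\coloneqq(\zeta_{<p}(\bk)\bmod p)_p\in\calA\coloneqq\prod_p\bbF_p\Big/\bigoplus_p\bbF_p
\]
of Kaneko and Zagier \cite{KanekoZagier}.
We write $\calZ_{\calA,k}$ for the $\bbQ$-span of the values of weight $k$ in the $\bbQ$-algebra $\calA$.
The stuffle product gives $\calZ_{\calA,k}\calZ_{\calA,l}\subset\calZ_{\calA,k+l}$.

Let $\bbI^{\rZ}_k\subset\bbI_k$ consist of the \emph{Zhao indices} $(k_1,\dots,k_r,2,1)$, where $r\geq0$ and $k_i\in\{2,3\}$.
For $k\geq3$ there are $d_{k-3}$ of them, where $\sum_{k}d_kX^k=1/(1-X^2-X^3)$.
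The sequence $d_k$ grows like a constant times $\rho^k$, where $\rho=1.3247\ldots$ is the real root of $X^3=X+1$.

\begin{conjecture}[Zhao {\cite[Conjecture~8.1 (ii)]{Zhao}}]\label{conj:Zhao}
For every $k\geq3$, the values $\zeta_{\calA}(\bk)$ with $\bk\in\bbI^{\rZ}_k$ form a basis of $\calZ_{\calA,k}$.
\end{conjecture}

One half of this conjecture is now known.

\begin{theorem}[Seki {\cite[Theorem~A]{Seki}}]\label{thm:Seki}
For every $k\geq1$, the values $\zeta_{\calA}(\bk)$ with $\bk\in\bbI^{\rZ}_k$ span $\calZ_{\calA,k}$.
\end{theorem}

The other half is therefore the inequality $\dim_{\bbQ}\calZ_{\calA,k}\geq d_{k-3}$ in each weight.
This inequality is also one of the hypotheses from which Seki deduces the Kaneko--Zagier isomorphism \cite[Theorem~E]{Seki} and its refinement modulo prime powers \cite{SekiRefined}.

Even the existence of a nonzero value of positive weight was open until recently.
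Seki \cite{SekiRegular} observed that $\calZ_{\calA,k}\neq0$ for all $k\neq1,2,4$ if there are infinitely many regular primes.
Let $B_n$ denote the Bernoulli numbers.
Matsusaka \cite{Matsusaka} proved unconditionally that at least one of $(B_{p-3})_p$ and $(B_{p-5})_p$ is nonzero in $\calA$, and Bachmann then settled weight $3$.

\begin{theorem}[Bachmann \cite{Bachmann}]
There are infinitely many primes $p$ with $B_{p-3}\not\equiv0\pmod p$.
Equivalently, $\dim_{\bbQ}\calZ_{\calA,3}=1$.
\end{theorem}

We prove an exponential lower bound that holds in every large weight.

\begin{maintheorem}\label{thm:A}
For every sufficiently large integer $k$, we have
\[
\dim_{\bbQ}\calZ_{\calA,k}\geq\frac{2^{k/3}}{k^2}.
\]
Hence at least $2^{k/3}/k^2$ of the values $\zeta_{\calA}(\bk)$ with $\bk\in\bbI^{\rZ}_k$ are linearly independent over $\bbQ$.
\end{maintheorem}

Since $\log2/(3\log\rho)=0.8216\ldots$, Theorems~\ref{thm:Seki} and~\ref{thm:A} give
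\[
d_{k-3}^{\,0.82}\leq\dim_{\bbQ}\calZ_{\calA,k}\leq d_{k-3}
\]
for all large $k$.
This falls short of Conjecture~\ref{conj:Zhao}, which remains open; see Remark~\ref{rem:limits}.

An element of $\calA$ can be nonzero and still vanish at almost all primes.
Our bound does not depend on such thin sets of primes.
For a set $\calP$ of primes, put
\[
\theta_{\calP}(X)\coloneqq\sum_{p\in\calP,\ p\leq X}\log p,\qquad
\delta(\calP)\coloneqq\limsup_{X\to\infty}\frac{\theta_{\calP}(X)}{X}.
\]
By the prime number theorem, $\delta(\calP)$ is the upper density of $\calP$ among all primes.
Let $\zeta_{\calP}(\bk)$ and $\calZ_{\calP,k}$ be the images of $\zeta_{\calA}(\bk)$ and $\calZ_{\calA,k}$ in $\calA_{\calP}\coloneqq\prod_{p\in\calP}\bbF_p/\bigoplus_{p\in\calP}\bbF_p$.

\begin{maintheorem}\label{thm:B}
For every $\varepsilon>0$ there are $c>0$ and $k_0$ such that
\[
\dim_{\bbQ}\calZ_{\calP,k}\geq c\,\frac{2^{k/3}}{k^{5/3}}
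\]
for every integer $k\geq k_0$ and every set $\calP$ of primes with $\delta(\calP)\geq\varepsilon$.
\end{maintheorem}

The uniformity in $\calP$ shows that a system of congruences of small corank fails at most primes.

\begin{corollary}\label{cor:density}
For each $k$, choose a system of homogeneous linear equations with integer coefficients, in unknowns indexed by $\bbI_k$, whose space of rational solutions has dimension at most $2^{k/3}/k^2$.
Let $\calP_k$ be the set of primes $p$ for which $(\zeta_{<p}(\bk))_{\bk\in\bbI_k}$ solves this system modulo $p$.
Then $\delta(\calP_k)\to0$ as $k\to\infty$.
\end{corollary}

\subsection{Two estimates from Hankel determinants}
Theorem~\ref{thm:B} rests on two estimates.
The first treats all weights up to a given bound together.

\begin{maintheorem}\label{thm:C}
Let $\calP$ be a set of primes with $\delta(\calP)>0$.
Put $f_w\coloneqq\dim_{\bbQ}\sum_{k=0}^w\calZ_{\calP,k}$ and $F_w\coloneqq f_0+\cdots+f_w$.
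Then, for every $w\geq0$,
\[
f_wF_w^2\geq\frac{\delta(\calP)^2\,2^w}{3200}.
\]
\end{maintheorem}

For real multiple zeta values, multiplication by powers of $\zeta(2)$ and $\zeta(3)$ would turn such an estimate into one for a single weight.
Two things prevent this in $\calA$.
The ring has zero divisors, and Theorem~\ref{thm:C} is compatible with the vanishing of every value whose weight is not divisible by some fixed integer $g\geq2$.
We need values of coprime weights that are nonzero at the same primes, and we need these primes to have positive upper density.
For a prime $p>W+1$, put
\[
S_W(p)\coloneqq\{j : 3\leq j\leq W,\ j\text{ odd},\ B_{p-j}\not\equiv0\pmod p\}.
\]
Write $H_n\coloneqq1+\frac12+\cdots+\frac1n$, with $H_0=0$.

\begin{maintheorem}\label{thm:D}
Let $g\geq2$ and $T\geq2$ be integers.
The primes $p$ such that $S_{18T}(p)\subset g\bbZ$ have upper density at most $512(12H_{18T}+2)/T$.
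\end{maintheorem}

In both proofs we construct a Hankel matrix whose rank is large in characteristic zero and drops modulo many primes.
We then compare the size of a nonzero minor with its divisibility.
This use of Hankel determinants follows Fauzan's proof of the irrationality of $\zeta(5)$, for which see \cite{FLSZ,Lai}.
Determinants were applied to finite multiple zeta values in \cite{Matsusaka}.

For Theorem~\ref{thm:C}, the matrix models the coefficient of $z^{p-1}$ in a product of two multiple polylogarithms.
This kind of coefficient extraction also underlies the shuffle relation for finite multiple zeta values \cite{KanekoZagier,Zhao}.
We control the rank by a Wronskian argument of Shidlovskii type \cite{BertrandBeukers,Shidlovskii}.

For Theorem~\ref{thm:D}, we take two copies of a congruence for binomial coefficients and twist one of them by a $g$th root of unity.
Cross-multiplication then removes the Bernoulli numbers $B_{p-j}$ with $g\mid j$, about which nothing is assumed.
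The logarithm of the common denominator grows only logarithmically in the weight, a saving of the kind used by Fischler \cite{Fischler}.
A Lucas-type congruence reduces the rank estimate to the invertibility of a Cauchy matrix.

We use the following conventions.
The least common multiple of the positive integers up to $x$ is denoted by $L(x)$, so that $\log L(x)\sim x$.
Finite sets of primes are ignored.
The function $\delta$ is subadditive.
Since $\theta_{\calP}$ is nondecreasing, the upper limit defining $\delta(\calP)$ can be taken along any increasing unbounded sequence whose consecutive ratios tend to $1$.

\section{Hankel matrices of multiple polylogarithms}
In this section, we express certain Taylor coefficients of multiple polylogarithms modulo $p$ by finite multiple zeta values.
We then prove a zero estimate for the resulting Hankel matrices and deduce Theorem~\ref{thm:C}.

\subsection{Taylor coefficients modulo \texorpdfstring{$p$}{p}}
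Let $\calH^1\coloneqq\bbQ+e_1\bbQ\langle e_0,e_1\rangle$, with the shuffle product $\sh$.
All words below belong to $\calH^1$, and $\lvert u\rvert$ is the length of a word $u$.
The words of length at most $n$ span a subspace $\calH^1_{\leq n}$ of dimension $2^n$.
We identify $(k_1,\dots,k_r)$ with $e_1e_0^{k_1-1}\cdots e_1e_0^{k_r-1}$ and extend $\zeta_{<p}$ and $\zeta_{\calP}$ linearly to $\calH^1$.
The multiple polylogarithms
\[
\Li(k_1,\dots,k_r)\coloneqq\sum_{0<n_1<\cdots<n_r}\frac{z^{n_r}}{n_1^{k_1}\cdots n_r^{k_r}}
\]
define an algebra homomorphism $\Li\colon(\calH^1,\sh)\to\bbQ[[z]]$, which sends the empty word $1$ to $1$.

For $i=0,1$, let $E_i$ be the linear operator on $\calH^1$ that deletes the last letter of a word ending in $e_i$ and kills every other word.
These operators are derivations for $\sh$, and
\begin{equation}\label{eq:dLi}
\frac{d}{dz}\Li(u)=\frac{\Li(E_0u)}{z}+\frac{\Li(E_1u)}{1-z}.
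\end{equation}

\begin{definition}
Define linear maps $\ell_a\colon\calH^1\to\calH^1$ for $a\geq1$ by $\ell_a(1)=0$ and the recursion
\begin{equation}\label{eq:ell}
-a\,\ell_a(u)=\ell_a(E_0u)+E_1u-\sum_{b=1}^a\ell_b(E_1u).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:ell}
Let $u$ be a word and $a\geq1$.
\begin{enumerate}
\item Only words $v$ with $\lvert v\rvert<\lvert u\rvert$ occur in $\ell_a(u)$, and the coefficient of $v$ lies in $L(a)^{\lvert v\rvert-\lvert u\rvert}\bbZ$.
The absolute values of the coefficients have sum at most $\lvert u\rvert$.
\item For every prime $p>a$, we have $[z^{p-a}]\Li(u)\equiv\zeta_{<p}(\ell_a(u))\pmod p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are clear for $u=1$, and (1) follows from \eqref{eq:ell} by induction on $\lvert u\rvert$.
For (2), note that $\sum_{n=0}^{p-1}[z^n]\Li(v)=\zeta_{<p}(v)$ for every word $v$.
The coefficient of $z^{p-a-1}$ in \eqref{eq:dLi} therefore gives
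\[
(p-a)[z^{p-a}]\Li(u)=[z^{p-a}]\Li(E_0u)+\zeta_{<p}(E_1u)-\sum_{b=1}^a[z^{p-b}]\Li(E_1u).
\]
All terms are $p$-integral.
Comparison with \eqref{eq:ell} completes the induction.
\end{proof}

Put $K\coloneqq\bbQ(z)\subset\widehat K\coloneqq\bbQ((z^{-1}))$ and $\vartheta\coloneqq z(1-z)\frac{d}{dz}$.
Whenever a $\bbQ$-vector space $V$ carries operators named $E_0$ and $E_1$, we equip $K\otimes V$ and $\widehat K\otimes V$ with
\[
\partial\coloneqq\vartheta+(1-z)E_0+zE_1.
\]
This operator preserves $\bbQ[z]\otimes V$ and raises the degree in $z$ by at most $1$.
Define a $K$-linear map $\Theta\colon K\otimes\calH^1\to\widehat K\otimes\calH^1$ by $\Theta(u)\coloneqq\sum_{a\geq1}\ell_a(u)z^{-a}$.
Multiplying \eqref{eq:ell} by $(1-z)z^{-a}$ and summing over $a$, we obtain
\begin{equation}\label{eq:Theta}
\vartheta\Theta(F)=\Theta(\partial F)-E_1F
\end{equation}
for $F\in\calH^1$.
By the Leibniz rule, this holds for all $F\in K\otimes\calH^1$.

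\subsection{A zero estimate}
We begin with a standard property of unipotent connections.

\begin{lemma}\label{lem:constant}
Let $V$ be a finite-dimensional $\bbQ$-vector space with operators $E_0,E_1$ that are strictly triangular in a common basis.
Every $\partial$-stable $K$-subspace $\calX\subset K\otimes V$ has the form $K\otimes X$, where $X\subset V$ is stable under $E_0$ and $E_1$.
\end{lemma}

\begin{proof}
We use induction on $\dim V$ and may assume that $\calX\neq0$.
Choose a basis $v_1,v_2,\dots$ such that $E_0v_j$ and $E_1v_j$ lie in the span of $v_1,\dots,v_{j-1}$.
Take $F=v_j+\sum_{i<j}\varphi_iv_i\in\calX$ with $j$ minimal.
Then $\partial F\in\calX$ involves only $v_1,\dots,v_{j-1}$, so $\partial F=0$.

If $\varphi_{i+1},\dots,\varphi_{j-1}$ are constant, the coefficient of $v_i$ in this equation reads $\varphi_i'=\alpha/z+\beta/(1-z)$ with $\alpha,\beta\in\bbQ$.
The derivative of a rational function has no residues, so $\varphi_i$ is constant too.
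Thus $F\in V$, and $\partial F=0$ gives $E_0F=E_1F=0$.
Now apply the induction hypothesis to $V/\bbQ F$.
\end{proof}

Let $m,n\geq1$, and let $\Lambda$ be a space of linear forms on $\calH^1_{\leq m+n-1}$.
Put
\[
U\coloneqq\calH^1_{\leq m},\qquad V\coloneqq\Lambda\otimes\calH^1_{\leq n},
\]
where $E_0,E_1$ act on the second factor of $V$.
We pair $\bbQ[z]\otimes U$ with $\bbQ[z]\otimes V$ by
\begin{equation}\label{eq:pairing}
\langle z^au,\ z^b\,x\otimes v\rangle\coloneqq x\bigl(\ell_{a+b+1}(u\sh v)\bigr)\in\bbQ.
\end{equation}
For $x\in\Lambda$ and a word $v$, set $\tau(x\otimes v)\coloneqq x(1)v$ if $\lvert v\rvert=n$, and $\tau(x\otimes v)\coloneqq0$ otherwise.
We extend $\tau$ linearly over $K$.

\begin{proposition}\label{prop:zero}
Suppose that $2^n\dim\Lambda<2^m$ and $D\geq2^{2m+1}$.
Let $\xi\in\bbQ[z]\otimes V$ have degree less than $D$, and assume that $\langle z^au,\xi\rangle=0$ for all $0\leq a<D$ and $u\in U$.
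Then $\tau(\xi)=0$.
\end{proposition}

\begin{proof}
Suppose that $\tau(\xi)\neq0$.
Let $E_i$ act on the dual space $U^*$ by $(E_i\lambda)(u)=-\lambda(E_iu)$.
Define $K$-linear maps $\Psi\colon K\otimes V\to\widehat K\otimes U^*$ and $\beta\colon K\otimes V\to K\otimes U^*$ by
\[
\Psi(x\otimes v)(u)\coloneqq x(\Theta(u\sh v)),\qquad\beta(x\otimes v)(u)\coloneqq x(E_1(u\sh v)).
\]
Since $E_0$ and $E_1$ are derivations, \eqref{eq:Theta} gives $\partial\Psi=\Psi\partial-\beta$.
Moreover, $\langle z^au,\xi\rangle$ is the coefficient of $z^{-a-1}$ in $\Psi(\xi)(u)$.
The hypothesis thus says that
\[
\Psi(\xi)=Q+R,\qquad Q\in\bbQ[z]\otimes U^*,\quad\deg R\leq-D-1.
\]

On $V\oplus U^*$, define
\[
E_i(\eta,\lambda)\coloneqq(E_i\eta,\ E_i\lambda+\beta(\eta))\qquad(i=0,1).
\]
These operators are strictly triangular in a common basis, because this is true on the stable subspace $U^*$ and on the quotient $V$.
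We have $\partial(\eta,\lambda)=(\partial\eta,\partial\lambda+\beta(\eta))$, so the map $(\eta,\lambda)\mapsto\Psi(\eta)-\lambda$ commutes with $\partial$.
Writing $\partial^i(\xi,Q)=(\partial^i\xi,Q_i)$, we obtain
\begin{equation}\label{eq:remainder}
\Psi(\partial^i\xi)-Q_i=\partial^iR.
\end{equation}
By Lemma~\ref{lem:constant}, the $K$-span of the vectors $\partial^i(\xi,Q)$ is $K\otimes X$ for a stable subspace $X\subset V\oplus U^*$.
Let $Y$ be the projection of $X$ to $V$, and let $S\coloneqq X\cap U^*$.
Put $r\coloneqq\dim Y$ and $s\coloneqq\dim S$.
The vectors $\partial^i(\xi,Q)$ with $0\leq i<r+s$ form a basis of $K\otimes X$, since the span stops growing at the first linear dependence.

We first show that $s\leq r$.
Choose linear forms $y_1,\dots,y_r$ on $V$ that restrict to a basis of $Y^*$.
Choose $u_1,\dots,u_s\in U$ whose evaluation maps form a basis of $S^*$.
Together they give a basis of $X^*$.
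Hence the square matrix with rows
\[
\bigl(y_1(\partial^i\xi),\dots,y_r(\partial^i\xi),\ Q_i(u_1),\dots,Q_i(u_s)\bigr),\qquad0\leq i<r+s,
\]
has a nonzero polynomial as its determinant.
On $K\otimes Y$, the map $\eta\mapsto\Psi(\eta)(u_j)$ is a $\widehat K$-linear combination of $y_1,\dots,y_r$.
By \eqref{eq:remainder}, replacing each $Q_i(u_j)$ by $-(\partial^iR)(u_j)$ therefore leaves the determinant unchanged.
Taking degrees gives
\[
0\leq r(D-1)-s(D+1)+\binom{r+s}{2}.
\]
Since $r+s\leq2^{m+1}$, the binomial coefficient is less than $D$.
This forces $s\leq r$.

It follows that $s\leq\dim V<\dim U$.
The annihilator of $S$ in $U$ is therefore nonzero, and it is stable under $E_0$ and $E_1$.
Take a nonzero element of this annihilator and apply the product of the $E_i$ that deletes a longest word occurring in it.
The result is a nonzero constant.
Hence
\begin{equation}\label{eq:S}
\lambda(1)=0\qquad\text{for all }\lambda\in S.
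\end{equation}

Since $\xi\in K\otimes Y$ and $\tau(\xi)\neq0$, there are an element $\sum_vx_v\otimes v\in Y$ and a word $v_0$ of length $n$ such that $x_{v_0}(1)\neq0$.
Apply to this element the product of the $E_i$ that deletes the last $n-1$ letters of $v_0$.
Every nonempty word begins with $e_1$, so we obtain an element of $Y$ of the form $\eta=x_{v_0}\otimes e_1+x'\otimes1$.
Choose $\lambda$ with $(\eta,\lambda)\in X$.
As $E_0\eta=0$, applying $E_0$ shows that $E_0\lambda+\beta(\eta)\in S$.
The value of this linear form at $1$ is $x_{v_0}(1)\neq0$, which contradicts \eqref{eq:S}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
Write $\delta\coloneqq\delta(\calP)$ and $f\coloneqq f_w$.
Let $n$ be the largest integer with $4^nf<2^{w+1}$.
It suffices to prove that
\begin{equation}\label{eq:goalC}
\delta\,2^n\leq40F_w,
\end{equation}
since then $2^{w+1}\leq4^{n+1}f\leq6400fF_w^2/\delta^2$.
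The inequality \eqref{eq:goalC} is clear for $n\leq3$, so assume that $n\geq4$.
Put $m\coloneqq w+1-n$.
Then $2^nf<2^m$.

Choose words $b_0=1,b_1,\dots,b_{f-1}$ of length at most $w$ such that, for each $j\leq w$, the values $\zeta_{\calP}(b_i)$ with $\lvert b_i\rvert\leq j$ form a basis of $\sum_{k\leq j}\calZ_{\calP,k}$.
Define linear forms $x_i$ on $\calH^1_{\leq w}$ by
\begin{equation}\label{eq:coordinates}
\zeta_{\calP}(u)=\sum_{i=0}^{f-1}x_i(u)\zeta_{\calP}(b_i),
\end{equation}
and let $\Lambda$ be their span.
Then $x_i(b_j)$ is $1$ for $i=j$ and $0$ otherwise, and $x_i$ vanishes on words shorter than $b_i$.
We also have
\begin{equation}\label{eq:Fw}
\sum_{i=0}^{f-1}(w+1-\lvert b_i\rvert)=F_w.
\end{equation}
These data stay fixed while $D\to\infty$.

Let $M$ be the matrix of the pairing \eqref{eq:pairing} in degrees less than $D$.
Its rows are indexed by $(a,u)$ and its columns by $(b,i,v)$, where $0\leq a,b<D$, $\lvert u\rvert\leq m$ and $\lvert v\rvert\leq n$.
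The entries are $x_i(\ell_{a+b+1}(u\sh v))$.
Call a column \emph{principal} if $i=0$ and $\lvert v\rvert=n$.
There are $2^{n-1}D$ principal columns.
By Proposition~\ref{prop:zero}, none of them occurs in a linear relation among the columns.
If $r_0$ denotes the rank of the remaining columns, then $M$ has rank
\[
r\coloneqq r_0+2^{n-1}D.
\]
Fix a nonzero minor $\Omega$ of size $r$.

We first bound the size of $\Omega$.
Let $N$ be a common denominator of the values of the $x_i$ on words.
By Lemma~\ref{lem:ell}~(1), the column $(b,i,v)$ becomes integral after multiplication by $NL(2D)^{w+1-\lvert b_i\rvert}$.
In view of \eqref{eq:Fw}, the number $\widetilde\Omega\coloneqq N^rL(2D)^{2^nDF_w}\Omega$ is a nonzero integer.
The entries of $M$ are bounded and $r=O(D)$, so
\begin{equation}\label{eq:upperC}
\log\lvert\widetilde\Omega\rvert\leq2^{n+1}F_wD^2+o(D^2).
\end{equation}

Next, let $p\in\calP$ with $p>2D$.
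If $D$ is large, then $M$ is $p$-integral and the $p$-component of \eqref{eq:coordinates} holds for every word of length at most $w$.
To a principal column $(b,0,v)$, add $\zeta_{<p}(b_i)$ times the column $(b,i,v)$ for each $i\geq1$.
By Lemma~\ref{lem:ell}~(2), the entry of the new column in row $(a,u)$ is congruent to
\[
\zeta_{<p}(\ell_{a+b+1}(u\sh v))\equiv\sum_{j=0}^{p-1}[z^j]\bigl(z^a\Li(u)\bigr)\cdot[z^{p-1-j}]\bigl(z^b\Li(v)\bigr)\pmod p.
\]
Modulo $p$, all the new columns thus lie in the span of $p$ vectors.
Hence $M$ has rank at most $r_0+p$ over $\bbF_p$.

Put $X\coloneqq2^{n-2}D$.
For $p\in\calP$ with $2D<p\leq X$, the submatrix defining $\Omega$ has corank at least $X$ modulo $p$, so $p^X$ divides $\widetilde\Omega$.
Comparison with \eqref{eq:upperC} gives
\[
\theta_{\calP}(X)\leq(8F_w+2)D+o(D).
\]
Dividing by $X$ and taking the upper limit, we obtain $\delta\,2^{n-2}\leq8F_w+2\leq10F_w$.
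This is \eqref{eq:goalC}.
\qed

\section{A twisted Hankel matrix and its rank}
In this section, we prove Theorem~\ref{thm:D}.
We first construct a matrix whose rank is small modulo the primes in question, and then show that its rank in characteristic zero is large.

Fix $g,T\geq2$ and a primitive $g$th root of unity $\omega$.
Put $W\coloneqq18T$, and let $\calP$ be the set of primes with $S_W(p)\subset g\bbZ$.
For $k,l\geq0$, define
\[
P_k(t)\coloneqq\frac{t(t+1)\cdots(t+k-1)}{k!},\qquad
\Gamma_{k,l}(t)\coloneqq(H_k-\omega H_l)\,t\,P_k(t)P_l(\omega t).
\]
Here $P_0=1$, and we set $P_k=0$ for $k<0$.
For $k\geq1$, we have
\begin{equation}\label{eq:Pk}
P_k(t)=\frac tk\prod_{i=1}^{k-1}\Bigl(1+\frac ti\Bigr).
\end{equation}

\begin{definition}
For $D\geq1$, let $N_D$ be the matrix over $\bbQ(\omega)$ whose entry in row $(i,i',u)$ and column $(j,j',v)$ is the derivative
\[
\Gamma_{i+j,\,i'+j'}^{(u+v)}(0),\qquad0\leq i,i',j,j'<D,\quad0\leq u,v\leq9T.
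\]
\end{definition}

\subsection{The rank modulo \texorpdfstring{$p$}{p}}
We use the classical congruence
\begin{equation}\label{eq:Glaisher}
\zeta_{<p}(j-1)\equiv(j-1)\frac{B_{p-j}}{j}\,p\pmod{p^2},
\end{equation}
which holds for each $j\geq2$ and all large $p$.
It goes back to Glaisher; see \cite[Section~2]{Zhao} and \cite{ZhouCai}.
Its right-hand side vanishes for even $j$.
Put
\[
G_p(t)\coloneqq\sum_{\substack{3\leq j\leq W\\ j\text{ odd}}}\frac{B_{p-j}}{j}t^j,\qquad
C_k(t)\coloneqq\frac tpP_k(t)+tP_k'(t)-P_{p+k}(t).
\]

\begin{lemma}\label{lem:congruence}
Let $p$ be sufficiently large in terms of $W$, and let $0\leq k<p$.
Then the coefficients of $C_k(t)$ in degrees at most $W$ are $p$-integral, and
\[
C_k(t)\equiv\bigl(tH_k+G_p(t)\bigr)P_k(t)\pmod{(p,t^{W+1})}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Pk} and \eqref{eq:Glaisher},
\[
pP_p(t)=t\exp\Bigl(\sum_{s\geq1}(-1)^{s-1}\zeta_{<p}(s)\frac{t^s}{s}\Bigr)\equiv t-pG_p(t)\pmod{(p^2,t^{W+1})}.
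\]
We also have $P_{p+k}(t)=P_p(t)P_k(t+p)\prod_{i=1}^k(1+p/i)^{-1}$.
Therefore, modulo $(p^2,t^{W+1})$,
\[
pP_{p+k}\equiv(t-pG_p)(P_k+pP_k')(1-pH_k)\equiv tP_k+p\bigl(tP_k'-(tH_k+G_p)P_k\bigr).
\]
Dividing by $p$ gives the assertion.
\end{proof}

\begin{proposition}\label{prop:lowrank}
Let $D$ be sufficiently large, and let $p\in\calP$ satisfy $p>2D$.
Then $N_D$ is congruent modulo $p$ to a matrix over $\bbZ_{(p)}[\omega]$ whose rank over $\bbQ(\omega)$ is at most $16Dp$.
\end{proposition}

\begin{proof}
Since $p\in\calP$, we have $G_p(\omega t)\equiv G_p(t)\pmod p$.
Lemma~\ref{lem:congruence} then gives, for $k,l<2D$,
\begin{equation}\label{eq:cross}
\Gamma_{k,l}(t)\equiv C_k(t)P_l(\omega t)-P_k(t)C_l(\omega t)\pmod{(p,t^{W+1})}.
\end{equation}
Form a matrix from the right-hand side in the same way that $N_D$ is formed from $\Gamma_{k,l}$.
It is congruent to $N_D$, because $u+v\leq W$.
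We bound its rank.

Say that a family of polynomials $(\varphi_k)$ \emph{separates into $r$ terms} if there are polynomials $\alpha_{\nu,i}$ and $\beta_{\nu,j}$ such that
\[
\varphi_{i+j}(s+t)=\sum_{\nu=1}^r\alpha_{\nu,i}(s)\beta_{\nu,j}(t)\qquad(0\leq i,j<D).
\]
From $\sum_kP_k(t)y^k=(1-y)^{-t}$ we obtain, for every integer $c\geq0$,
\[
P_{i+j+c}(s+t)=\sum_{-D<\nu<D+c}P_{i+\nu}(s)P_{j+c-\nu}(t).
\]
Thus $(P_k)$ separates into $2D$ terms and $(P_{p+k})$ into $p+2D$ terms.
Applying $(s+t)(\frac1p+\frac{\partial}{\partial s})$ to the identity with $c=0$ shows that $(\frac tpP_k+tP_k')$ separates into $4D$ terms.
Hence $(C_k)$ separates into $p+6D$ terms.

Now take $k=i+j$ and $l=i'+j'$ in the right-hand side of \eqref{eq:cross}, and evaluate it at $s+t$.
It becomes a sum of at most $4D(p+6D)$ products of a function of $(i,i',s)$ and a function of $(j,j',t)$.
The matrix entries are obtained by differentiating $u$ times in $s$ and $v$ times in $t$ at the origin.
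The rank is therefore at most $4D(p+6D)\leq16Dp$.
\end{proof}

\subsection{The rank in characteristic zero}
We apply the next lemma twice.

\begin{lemma}\label{lem:triangular}
Let $\nabla$ be either $d/dt$ or the forward difference operator.
Let $(\varphi_{\alpha\beta}(t))$ be a finite matrix of complex polynomials with $\deg\varphi_{\alpha\beta}\leq r_\alpha+s_\beta$, where $r_\alpha\geq T$ and $s_\beta\geq0$ are integers.
For any $t_0$, the matrix with rows $(\alpha,u)$, columns $(\beta,v)$ and entries
\[
(\nabla^{u+v}\varphi_{\alpha\beta})(t_0),\qquad0\leq u\leq r_\alpha,\quad0\leq v<s_\beta+T,
\]
has rank at least $T$ times that of the constant matrix $(\nabla^{r_\alpha+s_\beta}\varphi_{\alpha\beta})$.
\end{lemma}

\begin{proof}
Keep the rows with $u=r_\alpha-e$ and the columns with $v=s_\beta+e'$, where $0\leq e,e'<T$.
The block $(e,e')$ is zero for $e'>e$, and it equals the constant matrix for $e'=e$.
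\end{proof}

\begin{lemma}\label{lem:small}
Let $N^\circ$ be the matrix with rows $(i,i',u)$, columns $(j,j',v)$ and entries
\[
\Gamma_{i+j+1,\,i'+j'+1}^{(u+v)}(0),\qquad0\leq i,i',j,j'<4T,\quad0\leq u,v\leq9T.
\]
Then $\rank N^\circ\geq T^3$.
\end{lemma}

\begin{proof}
The polynomial $\Gamma_{k,l}$ has degree at most $k+l+1$.
Its derivative of that order is $\omega^lc_{k,l}$, where
\[
c_{k,l}\coloneqq(k+l+1)b_{k,l},\qquad b_{k,l}\coloneqq\binom{k+l}{k}(H_k-\omega H_l).
\]
Apply Lemma~\ref{lem:triangular} to the rows with $i\geq T$, taking $r_{(i,i')}=i+i'+3$ and $s_{(j,j')}=j+j'$.
The required values of $u$ and $v$ do not exceed $9T$.
After removing the powers of $\omega$ by scaling rows and columns, we obtain
\begin{equation}\label{eq:firststep}
\rank N^\circ\geq T\rank N',\qquad N'\coloneqq(c_{i+j+1,\,i'+j'+1}),
\end{equation}
where $T\leq i<4T$ and $0\leq i',j,j'<4T$.

Consider the operator $(\Pi a)_{k,l}\coloneqq a_{k,l}-a_{k-1,l}-a_{k,l-1}$, which kills $\binom{k+l}{k}$.
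For $k,l\geq1$, we have
\begin{align*}
(\Pi b)_{k,l}&=\frac1k\binom{k+l-1}{k-1}-\frac{\omega}{l}\binom{k+l-1}{l-1}=(1-\omega)\frac{(k+l-1)!}{k!\,l!},\\
(\Pi c)_{k,l}&=b_{k,l}+(k+l)(\Pi b)_{k,l}=b_{k,l}+(1-\omega)\binom{k+l}{k}.
\end{align*}
Consequently, for $k,l\geq2$,
\[
(\Pi^2c)_{k,l}=(1-\omega)\gamma_k(l),\qquad\gamma_k(t)\coloneqq\frac{(t+1)\cdots(t+k-1)}{k!}.
\]
Since $\omega\neq1$ and $2T-2\geq T$, the row space of $N'$ contains the rows of the matrix
\[
\bigl(\gamma_{i+j+1}(i'+j'+1)\bigr),\qquad2T\leq i<3T,\quad2\leq i'<4T.
\]
Keep the columns with $j<T$, and take successive differences in $i'$ and in $j'$.
With $\nabla$ the forward difference operator, this produces the matrix
\[
\bigl((\nabla^{u+v}\gamma_{i+j+1})(3)\bigr),\qquad0\leq u\leq4T-3,\quad0\leq v<4T.
\]
The polynomial $\gamma_{i+j+1}$ has degree $i+j$, and $\nabla^{i+j}\gamma_{i+j+1}=1/(i+j+1)$.
As $3T-1\leq4T-3$, Lemma~\ref{lem:triangular} applies with $r_i=i$ and $s_j=j$.
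The $T\times T$ Cauchy matrix $(1/(i+j+1))$ is invertible, so $\rank N'\geq T^2$.
Together with \eqref{eq:firststep}, this proves the lemma.
\end{proof}

\begin{proposition}\label{prop:highrank}
For every sufficiently large prime $q$, we have $\rank N_{4Tq}\geq(q-1)^2T^3$.
\end{proposition}

\begin{proof}
Let $q>8T$, so that all subscripts of $\Gamma$ occurring in $N_{4Tq}$ are less than $q^2$.
For $k<q^2$, formula \eqref{eq:Pk} shows that $P_k(qt)$ is $q$-integral.
Modulo $q$, it equals $P_{k/q}(t)$ if $q\mid k$ and vanishes otherwise.
Moreover, $qH_k\equiv H_{\lfloor k/q\rfloor}\pmod q$.
Thus, in $\bbZ_{(q)}[\omega][t]$,
\begin{equation}\label{eq:Lucas}
\Gamma_{k,l}(qt)\equiv\begin{cases}\Gamma_{k/q,\,l/q}(t)&\text{if }q\mid k\text{ and }q\mid l,\\0&\text{otherwise}\end{cases}\pmod q.
\end{equation}

Multiply each row of $N_{4Tq}$ by $q^u$ and each column by $q^v$.
For $1\leq a,a'<q$, group together the rows $(a+qi,a'+qi',u)$ and the columns $(q-a+qj,q-a'+qj',v)$, where $0\leq i,i',j,j'<4T$.
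By \eqref{eq:Lucas}, these rows and columns form a matrix that is congruent modulo $q$ to a direct sum of $(q-1)^2$ copies of $N^\circ$.
By Lemma~\ref{lem:small}, the matrix $N^\circ$ has a nonzero minor of size $T^3$.
This minor does not depend on $q$, so it is a unit of $\bbZ_{(q)}[\omega]$ for all large $q$.
The assertion follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}
Let $q$ tend to infinity through the primes, and put
\[
D\coloneqq4Tq,\qquad R\coloneqq(q-1)^2T^3,\qquad X\coloneqq\frac{R}{32D}.
\]
By Proposition~\ref{prop:highrank}, the matrix $N_D$ has a nonzero minor $\Omega$ of size $R$.
Note that $R$ is even.

Let $1\leq k<2D$ and $j\leq W$.
By \eqref{eq:Pk}, the coefficient of $t^j$ in $P_k(t)$ is a sum of reciprocals of products of $j$ distinct integers from $[1,2D]$.
The exponent of a prime $\ell$ in such a product is at most
\[
\sum_{e\geq1}\min\bigl(W,\lfloor2D/\ell^e\rfloor\bigr)=\sum_{h=1}^W\#\{e\geq1:\ell^e\leq2D/h\}.
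\]
Hence $A\coloneqq\prod_{h=1}^WL(2D/h)$ is a common denominator of these coefficients.
It is also a denominator of $H_k$.
Thus $A^3N_D$ has entries in $\bbZ[\omega]$, and $\log A=2H_WD+o(D)$.

The coefficients of $P_k$ are nonnegative and have sum $P_k(1)=1$.
The entries of $N_D$ are therefore $O(\log D)$ under every complex embedding.
It follows that every conjugate $\Omega'$ of the nonzero algebraic integer $A^{3R}\Omega$ satisfies
\begin{equation}\label{eq:upperD}
\log\lvert\Omega'\rvert\leq\bigl(6H_WD+o(D)\bigr)R.
\end{equation}

Let $p\in\calP$ with $2D<p\leq X$.
By Proposition~\ref{prop:lowrank}, the submatrix defining $\Omega$ has the form $M_0+pM_1$, where $M_0$ and $M_1$ have entries in $\bbZ_{(p)}[\omega]$ and $\rank M_0\leq R/2$.
Expanding the determinant multilinearly in its columns shows that $p^{R/2}$ divides $A^{3R}\Omega$.
The quotient of $A^{3R}\Omega$ by the product of all these prime powers is a nonzero algebraic integer, so one of its conjugates has absolute value at least $1$.
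Now \eqref{eq:upperD} gives
\[
\theta_{\calP}(X)\leq(12H_W+2)D+o(D).
\]
Finally, $X/D\to T/512$, and the ratio of consecutive values of $X$ tends to $1$ by the prime number theorem.
Therefore $\delta(\calP)\leq512(12H_W+2)/T$.
\qed

\section{Proof of main results}
We first deduce from Theorem~\ref{thm:D} that, at most primes, the weights of the nonzero values have no common factor.
This lets us move the estimate of Theorem~\ref{thm:C} into any prescribed large weight.

\begin{lemma}\label{lem:gcd}
For every $\varepsilon>0$ there is an integer $W$ with the following property.
Outside a set of primes of upper density at most $\varepsilon$, the set $S_W(p)$ is nonempty and has greatest common divisor $1$.
\end{lemma}

\begin{proof}
The bound in Theorem~\ref{thm:D} tends to $0$ as $T\to\infty$.
The elements of $S_W(p)$ are odd, so the case $g=2$ provides $W_0$ such that the primes with $S_{W_0}(p)=\varnothing$ have upper density at most $\varepsilon/2$.
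Next, choose $W\geq W_0$ such that, for each $2\leq g\leq W_0$, the primes with $S_W(p)\subset g\bbZ$ have upper density at most $\varepsilon/(2W_0)$.
At a prime outside all these sets, $\gcd S_W(p)$ is at most $W_0$ and differs from $2,\dots,W_0$.
\end{proof}

We also need the evaluation in depth two due to Hoffman \cite[Theorem~6.1]{Hoffman} and Zhao \cite[Theorem~3.1]{Zhao2008}.
In our convention it gives
\begin{equation}\label{eq:depth2}
\zeta_{\calA}(1,j-1)=(B_{p-j}\bmod p)_p\qquad(j\geq3\text{ odd}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $W$ be given by Lemma~\ref{lem:gcd} for $\varepsilon/2$.
It depends only on $\varepsilon$.
Suppose that $\delta(\calP)\geq\varepsilon$.
There are at most $2^W$ possibilities for $S_W(p)$.
By subadditivity, there is a nonempty set $S$ with $\gcd S=1$ such that
\[
\calP'\coloneqq\{p\in\calP:S_W(p)=S\}\qquad\text{satisfies}\qquad\delta(\calP')\geq2^{-W-1}\varepsilon.
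\]

By \eqref{eq:depth2}, the value $\zeta_{\calP'}(1,j-1)$ is a unit of $\calA_{\calP'}$ for every $j\in S$.
Let $a\coloneqq\min S$.
Since $S$ generates $\bbZ/a\bbZ$, every residue class modulo $a$ is represented by a sum of fewer than $a$ elements of $S$, with repetition allowed.
Hence every integer $n\geq W^2$ is a sum of elements of $S$.
By the stuffle product, $\calZ_{\calP',n}$ then contains a unit of $\calA_{\calP'}$.

Let $k\geq W^2$, and put $w\coloneqq k-W^2$ and $h\coloneqq\dim_{\bbQ}\calZ_{\calP',k}$.
For each $j\leq w$, multiplication by a unit in $\calZ_{\calP',k-j}$ embeds $\calZ_{\calP',j}$ into $\calZ_{\calP',k}$.
The quantities attached to $\calP'$ in Theorem~\ref{thm:C} therefore satisfy $f_w\leq kh$ and $F_w\leq k^2h$.
That theorem gives
\[
k^5h^3\geq\frac{(2^{-W-1}\varepsilon)^2\,2^{k-W^2}}{3200}.
\]
Since $\calZ_{\calP,k}$ surjects onto $\calZ_{\calP',k}$, this proves the assertion with constants depending only on $\varepsilon$.
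\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Theorem~\ref{thm:B} to the set of all primes, and note that $ck^{-5/3}\geq k^{-2}$ for large $k$.
This proves the first assertion.
By Theorem~\ref{thm:Seki}, the values with Zhao indices contain a basis of $\calZ_{\calA,k}$, which gives the second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
The chosen equations hold among the values $\zeta_{\calP_k}(\bk)$, so $\dim_{\bbQ}\calZ_{\calP_k,k}\leq2^{k/3}/k^2$.
If $\delta(\calP_k)\geq\varepsilon$ held for some $\varepsilon>0$ and infinitely many $k$, this would contradict Theorem~\ref{thm:B}.
\end{proof}

\begin{remark}\label{rem:limits}
Conjecture~\ref{conj:Zhao} predicts the growth rate $\rho=1.3247\ldots$, whereas we obtain $2^{1/3}=1.2599\ldots$.
The exponential loss occurs only in Theorem~\ref{thm:C}.
To exclude a dimension $f$, the comparison of size and divisibility needs $2^n$ to be larger than $f$, and Proposition~\ref{prop:zero} needs $2^m>2^nf$.
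Since $m+n=w+1$, this argument cannot go beyond $f^3\approx2^w$.
It also does not identify which of the values with Zhao indices are independent, and it gives no information in small weights.
\end{remark}

\end{document}
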